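# Kakutani's theorem without the Markov property: polar sets and images of fractional Brownian motion and other Gaussian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the probability that the graph of a nondeterministic Gaussian field hits a set is comparable to the capacity of that set. In particular, a set is polar for $N$-parameter fractional Brownian motion in $\mathbb R^d$ if and only if its Bessel–Riesz capacity of order $d-N/H$ is zero. The corresponding statements hold for fractional Brownian sheets and for the linear stochastic heat equation. We obtain a necessary and sufficient condition for the image of a set under fractional Brownian motion with an arbitrary Borel drift to have positive Lebesgue measure. We also prove a conjecture of Hakiki, Lee and Xiao on polarity of points, and answer a question of Erraoui and Hakiki on interior points.

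## 1. Introduction

Write $|\cdot|$ for Lebesgue measure and $\mathcal H^\beta$ for Hausdorff measure. Write $\mathcal C_\beta$ for the Bessel–Riesz capacity, whose kernel is $|x|^{-\beta}$, $\log(e/(|x|\wedge1))$ or $1$ according as $\beta>0$, $\beta=0$ or $\beta<0$. Let $B:\mathbb R^N\to\mathbb R^d$ be fractional Brownian motion (fBm) of index $H\in(0,1)$.

### 1.1. Previous results

Kakutani [Kak] proved that Brownian motion hits a set with positive probability exactly when the set has positive capacity. Hawkes [Ha] characterized the time sets whose Brownian image has positive measure, and Watson [Wa] treated space-time sets. Exact criteria are also known for the Brownian sheet [KS, KX, LX]. All of these results rest on a Markov property.

Without a Markov property, the best general estimate has been
$$c\,\mathcal C_{d-Q}(F)\le \mathbb P\{X(T)\cap F\ne\emptyset\}\le C\,\mathcal H^{d-Q}(F),\tag{1.1}$$
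where $T$ is a box and $Q$ is its dimension in the canonical metric of $X$. See [Xi] for fBm, [DKN] for the stochastic heat equation, and [BLX] for anisotropic fields. This leaves undecided every set of zero capacity and positive Hausdorff measure.

Some critical cases have been settled by special arguments: points [Ta, MT, DMX, HLX], and sets satisfying a Minkowski-type condition [LSXY]. In April 2026, Hakiki, Lee and Xiao [HLX] recorded that the polarity problem had not been resolved for any Gaussian field other than the Brownian sheet.

The same gap appears for images. Kahane [Kah] showed that $\mathcal C_{Hd}(A)>0$ is sufficient, and $\mathcal H^{Hd}(A)>0$ necessary, for $|B(A)|>0$. For a drift $f$, Erraoui and Hakiki [EH1] proved that $|(B+f)(A)|>0$ when the graph $\mathrm{Gr}_Af$ has parabolic dimension greater than $Hd$. They later obtained bounds of the type (1.1) in this setting [EH2].

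We close these gaps.

### 1.2. The main theorem

Let $(T,\delta)$ be a compact metric space. Let $X=(X^1,\dots,X^d)$ be a continuous centered Gaussian field on $T$ with i.i.d. coordinates, and put $\rho(s,t)=\|X^1_s-X^1_t\|_2$. We make two assumptions.

**(A1)** The metric $\delta$ is doubling (each ball is covered by boundedly many balls of half the radius), and $\rho\asymp\delta^H$ for some $H\in(0,1)$.

**(A2)** There are functions $\pi_1,\dots,\pi_n:T\to\mathbb R$ and $c_0>0$ such that for all $s,t\in T$,
$$\max_{1\le i\le n}\operatorname{Var}\big(X^1_s\,\big|\,X^1_u:\ \pi_i(u)\le\pi_i(t)\big)\ge c_0^2\,\rho(s,t)^2 .$$

In our examples the $\pi_i$ are the coordinate functions and their negatives. Then (A2) is a weak form of strong local nondeterminism, in which one conditions only on a half-space.

Let $p_a$ be the density of $\mathcal N(0,a^2I_d)$. The *energy* of a finite positive measure $\mu$ on $T\times\mathbb R^d$ is
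$$\begin{aligned}\mathcal E(\mu)&=\lim_{\varepsilon\downarrow0}\iint p_{\sqrt{\rho(s,t)^2+\varepsilon^2}}(y-y')\,\mu(dt,dy)\,\mu(ds,dy')\\&=(2\pi)^{-d}\int_{\mathbb R^d}\mathbb E\Big|\int e^{-i\xi\cdot(y-X_t)}\mu(dt,dy)\Big|^2d\xi .\end{aligned}\tag{1.2}$$
Fourier inversion shows that the limit is increasing and that the two expressions agree. For Borel $K\subset T\times\mathbb R^d$ put
$$\operatorname{Cap}(K)=\sup\{1/\mathcal E(\mu):\ \mu\text{ a probability measure on }K\},\qquad W(K)=\{y-X_t:(t,y)\in K\}.$$

**Theorem 1.** *Assume (A1) and (A2).*

*(i) There is $C<\infty$ such that for every Borel set $K\subset T\times\mathbb R^d$,*
$$\operatorname{Cap}(K)\le\mathbb E|W(K)|\le C\operatorname{Cap}(K).$$
*If $\operatorname{Cap}(K)>0$, then $|W(K)|>0$ almost surely.*

*(ii) Suppose also that $\operatorname{Var}X^1_t>0$ on $T$. For each $b<\infty$ there is $C_b$ such that for every Borel set $K\subset T\times[-b,b]^d$,*
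$$C_b^{-1}\operatorname{Cap}(K)\le\mathbb P\{\exists t\in T:(t,X_t)\in K\}\le C_b\operatorname{Cap}(K).$$

The lower bounds are standard second-moment estimates. The upper bounds are new.

### 1.3. Consequences

**Theorem 2 (polar sets).** *Let $X$ be one of the following $\mathbb R^d$-valued fields, on a compact box $T$ with nonempty interior.*

* *Fractional Brownian motion, with $T\subset\mathbb R^N\setminus\{0\}$ and $Q=N/H$.*
* *The fractional Brownian sheet of indices $H_1,\dots,H_N\in(0,1)$, with $T\subset(0,\infty)^N$ and $Q=\sum_j1/H_j$.*
* *The solution of $\partial_tu=\partial_x^2u+\dot W$, $u(0,\cdot)=0$, driven by $d$ independent space-time white noises, with $T\subset(0,\infty)\times\mathbb R$ and $Q=6$.*

*Then, uniformly over Borel sets $F\subset[-b,b]^d$,*
$$\mathbb P\{X(T)\cap F\neq\emptyset\}\asymp\mathcal C_{d-Q}(F).$$

For example, when $d>Q$ every Borel set of finite $\mathcal H^{d-Q}$-measure is polar. When $d=Q$, a small ball of radius $\varepsilon$ is hit with probability of exact order $1/\log(1/\varepsilon)$.

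**Theorem 3 (images).** *Let $A\subset\mathbb R^N$ be a bounded Borel set and let $f:A\to\mathbb R^d$ be Borel. Then $|(B+f)(A)|>0$ almost surely if $A$ carries a probability measure $\nu$ with*
$$\iint\Big|\int e^{-i(\tau\cdot t+\xi\cdot f(t))}\nu(dt)\Big|^2\frac{|\xi|^2\,d\tau\,d\xi}{(|\xi|^{1/H}+|\tau|)^{N+2H}}<\infty .$$
*Otherwise $|(B+f)(A)|=0$ almost surely. For $f=0$, the condition is equivalent to $\mathcal C_{Hd}(A)>0$.*

The next result proves the conjecture stated in the introduction of [HLX]. It was proved there for $\sigma(r)=r^H\log^\gamma(1/r)$. We do not need the assumption of stationary increments.

**Theorem 4 (points).** *Let $X$ be a continuous centered Gaussian field on $\mathbb R^N$ with $d$ i.i.d. coordinates and $\operatorname{Var}X^1_t>0$ for $t\neq0$. Let $\sigma$ be positive, continuous and nondecreasing on $(0,\delta_0]$, and regularly varying at $0$ with index in $(0,1)$. Suppose that $\rho(s,t)\le C\sigma(|s-t|)$ for $|s-t|\le\delta_0$, and that*
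$$\operatorname{Var}(X^1_s\mid X^1_u:\ r\le|u-s|\le\delta_0)\ge c\,\sigma(r)^2\qquad(0<r\le|s|\wedge\delta_0).$$
*Then points are polar for $X$ on $\mathbb R^N\setminus\{0\}$ if and only if $\int_0^{\delta_0}r^{N-1}\sigma(r)^{-d}dr=\infty$.*

Finally, we answer the question in [EH1, Remark 3.6]. Here $\dim_{\Psi,H}$ is the parabolic Hausdorff dimension. It is defined by covers with boxes $I\times J$, where $I$ is an interval and $J$ is a cube of side $|I|^H$, each box being given size $|I|$.

**Theorem 5 (interior points).** *Let $N=1$, and let $A\subset[0,1]$ and $f:[0,1]\to\mathbb R^d$ be Borel. If $\dim_{\Psi,H}(\mathrm{Gr}_Af)>Hd$, then $(B+f)(A)$ has nonempty interior almost surely.*

### 1.4. The method

As in the Markov theory [FS, BPP, KS], we show that a hitting distribution has small energy by conditioning an occupation functional on the past. Without the Markov property, the past predicts a displacement of the field at every scale. At a hitting time these displacements could be atypically large on exactly the scales that carry the energy.

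To handle this, we write $X=U+V$ with $U,V$ independent and identically distributed. By symmetry, a scale that is atypical for $X$ is atypical for $V$ with conditional probability at least $1/2$. Given $V$, the inequality we want to prove applies to $U$, with the same unknown best constant $\Lambda$. Since atypical scales of $V$ are rare, they contribute only a small multiple of $\Lambda$. This leads to $\Lambda\le C+C\sqrt\Lambda+\Lambda/2$.

## 2. Two lemmas on energy

Assouad's theorem [As] states that if $(T,\delta)$ is doubling and $0<\theta<1$, then $(T,\delta^\theta)$ has a bi-Lipschitz embedding in a Euclidean space. Take $\theta\in(H,1)$ and rename $H/\theta$ as $H$. After decreasing $c_0$, we may assume in Sections 2–4 that
$$T\subset\mathbb R^N,\qquad c_0|s-t|^H\le\rho(s,t)\le c_0^{-1}|s-t|^H,\qquad 0<H<1.\tag{2.1}$$
Both (2.1) and (A2) pass to subsets of $T$. In Sections 2 and 3, constants depend only on $d,N,H,n,c_0$ unless otherwise indicated.

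Let $\mathcal E_\lambda$ be defined by the first line of (1.2) with $p_{\lambda\sqrt{|s-t|^{2H}+\varepsilon^2}}$ as the kernel. Write $\hat\mu(\tau,\xi)=\int e^{-i(\tau\cdot t+\xi\cdot y)}d\mu$.

**Lemma 2.1.** *For each fixed $\lambda>0$, uniformly over finite positive measures $\mu$,*
$$\mathcal E(\mu)\asymp\mathcal E_\lambda(\mu)\asymp\iint|\hat\mu(\tau,\xi)|^2\frac{|\xi|^2}{(|\xi|^{1/H}+|\tau|)^{N+2H}}\,d\tau\,d\xi .$$

*Proof.* Let $q_a$ be the stable density on $\mathbb R^N$ with characteristic function $e^{-a^2|t|^{2H}/2}$. Fourier inversion and monotone convergence give
$$\mathcal E_\lambda(\mu)=(2\pi)^{-d}\iint|\hat\mu(\tau,\xi)|^2q_{\lambda|\xi|}(\tau)\,d\tau\,d\xi.$$
The classical estimate $q_a(\tau)\asymp a^2(a^{1/H}+|\tau|)^{-N-2H}$ [BG] gives the second comparison. Since $p_a\le(a'/a)^dp_{a'}$ for $a\le a'$, (2.1) gives $c\,\mathcal E_{c_0}\le\mathcal E\le C\mathcal E_{1/c_0}$. The first comparison follows. ∎

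Fix a smooth $\phi\ge0$ supported in $[-1,1]^N$ with $\sum_{a\in\mathbb Z^N}\phi(\cdot-a)=1$. For $\ell\in2^{\mathbb Z}$ put $\phi_{\ell,a}(t)=\phi(t/\ell-a)$. With $\psi(u)=u^2(1+u)^{-(N+3)/H}$, define
$$\Delta_{\ell,a}(\mu)=\int_{\mathbb R^d}\Big|\int\phi_{\ell,a}(t)e^{-i\xi\cdot y}\mu(dt,dy)\Big|^2\psi(\ell^H|\xi|)\,d\xi .$$
This measures the spatial oscillation of $\phi_{\ell,a}\mu$ at scale $\ell^H$.

For a half-open dyadic cube $R\subset\mathbb R^N$ of side $\ell$, let $R^*$ be its closed $3\ell$-neighborhood. Let $\mathcal A(R,k)$ be the set of $a$ for which the support of $\phi_{2^{-k}\ell,a}$ meets $R^*$. It has at most $C2^{kN}$ elements. Put
$$\Delta_R(\mu)=\sum_{k\ge0}2^{-k}\sum_{a\in\mathcal A(R,k)}\Delta_{2^{-k}\ell,a}(\mu).$$

**Lemma 2.2.** *We have $\sum_R\Delta_R(\mu)\le C\mathcal E(\mu)$, where the sum is over dyadic cubes of all sizes.*

*Proof.* For each $k$, a given term $\Delta_{\ell',a}$ occurs for boundedly many $R$. So it suffices to bound $\sum_{\ell,a}\Delta_{\ell,a}(\mu)$.

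Let $\nu$ be a finite complex measure on $\mathbb R^N$. Apply the Sobolev inequality on unit cubes to $u\mapsto\int\phi(t/\ell-u)\nu(dt)$. Plancherel's theorem and the rapid decay of $\hat\phi$ give
$$\sum_a\Big|\int\phi_{\ell,a}\,d\nu\Big|^2\le C\ell^N\int|\hat\nu(\tau)|^2(1+\ell|\tau|)^{-N-3}d\tau .$$
Apply this for each $\xi$, and write $z=|\tau|+|\xi|^{1/H}$. We obtain
$$\sum_{\ell,a}\Delta_{\ell,a}(\mu)\le C\iint|\hat\mu(\tau,\xi)|^2|\xi|^2\sum_{\ell\in2^{\mathbb Z}}\frac{\ell^{N+2H}}{(1+\ell z)^{N+3}}\,d\tau\,d\xi .$$
The inner sum is at most $Cz^{-N-2H}$. Now use Lemma 2.1. ∎

## 3. The main inequality

In this section $T$ is finite. Let $\Omega=(\mathbb R^d)^T$, and let $\mathbb Q$ be the product of Lebesgue measure on $\mathbb R^d$ and the law of $X$ on $\Omega$.

**Proposition 3.1.** *Let $G_t:\mathbb R^d\times\Omega\to[0,\infty)$, $t\in T$, be Borel functions with $G=\sum_tG_t\in L^1(\mathbb Q)\cap L^2(\mathbb Q)$. Put*
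$$g_t(y)=\mathbb E\,G_t(y-X_t,X),\qquad\mu=\sum_t\delta_t\otimes g_t(y)\,dy .$$
*Then $\mathcal E(\mu)\le C\|G\|_{L^2(\mathbb Q)}^2$, with $C$ independent of the finite set $T$.*

In the application, $G_t$ indicates that the graph of $x+X$ first hits a given set at time $t$. Then $\mu$ is the hitting distribution.

*Proof.* Normalize $\|G\|_2=1$. By Jensen's inequality and positivity, $\sum_t\|g_t\|_2^2\le\sum_t\|G_t\|_2^2\le1$. Put $\Phi(x,\omega)=\sum_sg_s(x+\omega_s)$. Then
$$\mathcal E(\mu)=\sum_t\|g_t\|_2^2+\sum_{s\ne t}\langle g_t,p_{\rho(s,t)}*g_s\rangle=\|\Phi\|^2_{L^2(\mathbb Q)} .\tag{3.1}$$
Let $\Lambda$ be the supremum of $\mathcal E(\mu)$ over all normalized families $(G_t)$. By (3.1), $\Lambda\le\#T<\infty$. We must show that $\Lambda\le C$.

We lift $\mu$ to a measure $\Pi$ on triples $\zeta=(t,y,\omega)\in T\times\mathbb R^d\times\Omega$, defined by
$$\int\varphi\,d\Pi=\sum_t\int\mathbb E\big[G_t(x,X)\,\varphi(t,x+X_t,X)\big]dx .$$
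Its $(t,y)$-marginal is $\mu$. A second triple is always written $\zeta'=(s,y',\omega')$.

### Step 1. A martingale bound

Let $\mathcal F^i_t$ be generated by the increments $X_u-X_{u'}$ with $\pi_i(u),\pi_i(u')\le\pi_i(t)$. For fixed $i$, these σ-fields are totally ordered by inclusion.

Given $\mathcal F^i_t$, the increment $X_s-X_t$ is Gaussian with mean $m^i_{ts}(X)$ and covariance $(\sigma^i_{ts})^2I_d$. Here $m^i_{ts}:\Omega\to\mathbb R^d$ is linear, and $m^i_{tt}=0$. The number $\sigma^i_{ts}$ is the $L^2$-distance from $X^1_s-X^1_t$ to the span of the conditioning increments. Hence
$$\sigma^i_{ts}\le\rho(s,t),\qquad|\sigma^i_{ts}-\sigma^i_{ts'}|\le\rho(s,s'),\qquad\max_i\sigma^i_{ts}\ge c_0\rho(s,t),\tag{3.2}$$
where the last inequality comes from (A2). Define
$$\Gamma(\zeta,\zeta')=\sum_{i:\ \sigma^i_{ts}>0}p_{\sigma^i_{ts}}\big(y'-y-m^i_{ts}(\omega)\big).$$
We claim that
$$\iint\Gamma\,d\Pi\,d\Pi\le2n\sqrt\Lambda .\tag{3.3}$$

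Fix $i$, and let $o\in T$ minimize $\pi_i$. The substitution $z=x+\omega_o$ preserves $\mathbb Q$. For fixed $z$, the point $x+X_t=z+X_t-X_o$ is $\mathcal F^i_t$-measurable. Since the $g_s$ are nonnegative,
$$Z^i_t:=\sum_{s:\ \sigma^i_{ts}>0}(p_{\sigma^i_{ts}}*g_s)\big(x+X_t+m^i_{ts}(X)\big)\le\mathbb E\big[\Phi(z-X_o,X)\,\big|\,\mathcal F^i_t\big].$$
Apply Doob's $L^2$ inequality for each $z$ and integrate in $z$. This gives $\|\max_tZ^i_t\|_{L^2(\mathbb Q)}\le2\|\Phi\|_2\le2\sqrt\Lambda$. The left side of (3.3) equals $\sum_i\sum_t\int G_tZ^i_t\,d\mathbb Q$, which is at most $\sum_i\|G\|_2\|\max_tZ^i_t\|_2$. This proves (3.3).

### Step 2. Localization

For a dyadic cube $R$ of side $\ell$, put $r=\ell^H$ and
$$D_R=\{(t,s)\in T^2:\ t\in R,\ \ell\le|t-s|<2\ell\},$$
$$D^*_R=\{(t,s)\in(T\cap R^*)^2:\ \ell/2\le|t-s|\le3\ell\}.$$
The sets $D_R$ partition the off-diagonal pairs. The sets $D_R^*$ are symmetric and have bounded overlap. From now on we consider only cubes with $D_R\neq\emptyset$.

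For any $L_0\geq1$,
$$p_a(y)\le a^{-d}\mathbf 1\{|y|\le L_0a\}+2^de^{-3L_0^2/8}p_{2a}(y).$$
Insert this in the off-diagonal part of $\mathcal E_1(\mu)$. By Lemma 2.1, $\mathcal E_2(\mu)\le C\mathcal E_1(\mu)<\infty$. So the last term can be absorbed if $L_0$ is a large enough constant. With $L=2L_0$ we obtain
$$\mathcal E(\mu)\le C+C\sum_RI_R(\Pi,\Pi),\tag{3.4}$$
where, for positive measures $P,P'$ on triples,
$$I_R(P,P')=r^{-d}\iint\mathbf 1\{(t,s)\in D_R,\ |y-y'|\le Lr\}\,P(d\zeta)P'(d\zeta').$$
We will compare this quantity with
$$S_R(P,P')=\iint\mathbf 1\{(t,s)\in D^*_R\}\,\big(\Gamma(\zeta,\zeta')+\Gamma(\zeta',\zeta)\big)\,P(d\zeta)P'(d\zeta').$$
By (3.3) and bounded overlap,
$$\sum_RS_R(\Pi,\Pi)\le C\sqrt\Lambda .\tag{3.5}$$

Define a seminorm on $\Omega$ by
$$w_R(\omega)=\max_{i\le n,\ t\in T}\ \max_{s\ne s'\in T\cap R^*}\frac{|\omega_s-\omega_{s'}|+|m^i_{ts}(\omega)-m^i_{ts'}(\omega)|}{\ell^{H/2}|s-s'|^{H/2}} .$$
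For every $1<p<\infty$,
$$\|w_R(X)\|_p\le C_p .\tag{3.6}$$
To see this, consider the maximum of $|X_s-X_{s'}|$ over $s,s'\in T\cap R^*$ with $|s-s'|\le2^{-k}\operatorname{diam}R^*$. By (2.1) and Dudley's chaining bound, its $L^p$ norm is at most $C_p\ell^H2^{-kH}\sqrt{1+k}$. Summing over $k$ shows that
$$\Theta=\max_{s\ne s'\in T\cap R^*}\frac{|X_s-X_{s'}|}{\ell^{H/2}|s-s'|^{H/2}}$$
has $L^p$ norm at most $C_p$. Since $m^i_{ts}(X)-m^i_{ts'}(X)=\mathbb E[X_s-X_{s'}\mid\mathcal F^i_t]$, we have $w_R(X)\le\Theta+\max_{i,t}\mathbb E[\Theta\mid\mathcal F^i_t]$. Doob's inequality now gives (3.6).

### Step 3. Splitting the field

Write $X=U+V$, where $U$ and $V$ are independent copies of $X/\sqrt2$. For $v\in\Omega$ define $\Pi^v$ by
$$\int\varphi\,d\Pi^v=\sum_t\int\mathbb E\big[G_t(x,U+v)\,\varphi(t,x+U_t+v_t,U+v)\big]dx .$$
Then $\mathbb E\,\Pi^V=\Pi$. Let $\mu^v$ be the image of $\Pi^v$ under $(t,y,\omega)\mapsto(t,y-v_t)$. Its density at time $t$ is $y\mapsto\mathbb E\,G_t(y-U_t,U+v)$.

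Thus $\mu^v$ is the measure of Proposition 3.1 for the field $U$ and the functions $G_t(\cdot,\cdot+v)$. These functions lie in $L^1\cap L^2$ for almost every $v$ under the law of $V$, and we consider only such $v$.

By dilation of $\mathbb R^d$, the best constant in the proposition for $U$ is also $\Lambda$. By Lemma 2.1, the energies associated with $U$ and $X$ are comparable. So $\mathcal E(\mu^v)\le C\Lambda\int\mathbb E\,G(x,U+v)^2dx$. Averaging over $v$ and applying Lemma 2.2,
$$\sum_R\mathbb E\,\Delta_R(\mu^V)\le C\Lambda .\tag{3.7}$$

Let $\Pi^v_R$ be the restriction of $\Pi^v$ to $\{w_R(\omega)\le2w_R(v)\}$. Since $w_R$ is a seminorm,
$$\mathbf 1\{w_R(X)\le2w_R(U)\}+\mathbf 1\{w_R(X)\le2w_R(V)\}\ge1 .$$
The pairs $(X,U)$ and $(X,V)$ have the same law. It follows that $\mathbb E\,\Pi^V_R\ge\frac12\Pi$ as measures. If $\tilde V$ is an independent copy of $V$, we therefore have
$$I_R(\Pi,\Pi)\le4\,\mathbb E\,I_R(\Pi^V_R,\Pi^{\tilde V}_R).\tag{3.8}$$

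### Step 4. Two deterministic estimates

Fix $R$, $v$ and $\tilde v$, and put $M=1+w_R(v)+w_R(\tilde v)$. We claim that, for a constant exponent $p_0$,
$$I_R(\Pi^v_R,\Pi^{\tilde v}_R)\le Ce^{CM^2}S_R(\Pi^v,\Pi^{\tilde v}),\tag{3.9}$$
$$I_R(\Pi^v_R,\Pi^{\tilde v}_R)\le C\,S_R(\Pi^v,\Pi^{\tilde v})+CM^{p_0}\sqrt{\Delta_R(\mu^v)\,\Delta_R(\mu^{\tilde v})}.\tag{3.10}$$
It is essential that the coefficient of $S_R$ in (3.10) does not depend on $M$.

Both $\Pi_R^v$ and $\Pi_R^{\tilde v}$ are carried by $\{w_R(\omega)\le2M\}$. For such $\omega$, since $m^i_{tt}=0$,
$$|m^i_{ts}(\omega)|\le4Mr\qquad\text{for }(t,s)\in D^*_R .\tag{3.11}$$

*Proof of (3.9).* Let $(t,s)\in D_R$, $|y-y'|\le Lr$ and $w_R(\omega)\le 2M$. By (3.2), there is $i$ with $\sigma^i_{ts}\asymp r$. By (3.11), $\Gamma(\zeta,\zeta')\ge ce^{-CM^2}r^{-d}$. Integrating gives (3.9).

*Proof of (3.10).* The idea is that a large displacement is harmless wherever one of the two measures is nearly flat in space. Where neither is flat, both are controlled by their oscillations.

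**(a) A finer partition.** Let $\eta_0\le1/4$ be a small constant, chosen in (c). Let $k\ge0$ be the least integer such that $\eta=2\sqrt N\,2^{-k}$ satisfies $\eta\le\eta_0$ and $M\eta^{H/2}\le1$. Then $2^k\le CM^{2/H}$.

Write $\phi_a=\phi_{2^{-k}\ell,a}$ and $T_a=T\cap\{\phi_a>0\}$, so that $\operatorname{diam}T_a\le\eta\ell$. Call $(a,b)$ *relevant* if $T_a\times T_b$ meets $D_R$. In that case $T_a\times T_b\subset D^*_R$, and $a,b\in\mathcal A(R,k)$. Hence, on $T^2$,
$$\mathbf 1_{D_R}(t,s)\le\sum_{(a,b)\text{ relevant}}\phi_a(t)\phi_b(s)\le\mathbf 1_{D^*_R}(t,s).\tag{3.12}$$
For each index $a$ occurring in a relevant pair, in either position, choose $t_a\in T_a$. By the choice of $k$, for $s\in T_a$ and $w_R(\omega)\le2M$ we have, for all $i$ and $t$,
$$|v_s-v_{t_a}|\le r,\qquad|\tilde v_s-\tilde v_{t_a}|\le r,\qquad|m^i_{ts}(\omega)-m^i_{tt_a}(\omega)|\le2r .\tag{3.13}$$

**(b) Local densities.** Fix a smooth $\kappa:\mathbb R^d\to[0,1]$ equal to $1$ on $\{|z|\le L+1\}$ and to $0$ on $\{|z|\ge L+2\}$. Define
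$$F^*_a(z)=r^{-d}\int\phi_a(t)\,\mathbf 1\{|z-y|\le Lr\}\,\Pi^v_R(d\zeta),$$
$$F_a(z)=r^{-d}\int\phi_a(t)\,\kappa\Big(\frac{z-y+v_t-v_{t_a}}r\Big)\,\Pi^v(d\zeta),$$
$$F^-_a(z)=\inf_{|h|\le(L+4)Mr}F_a(z+h),\qquad\alpha_a=F_a-F^-_a .$$
Define $\tilde F^*_b,\tilde F_b,\tilde F^-_b,\tilde\alpha_b$ in the same way from $\tilde v$. By (3.13),
$$F^*_a(z)\le F_a(z)\le r^{-d}\int\phi_a(t)\,\mathbf 1\{|z-y|\le(L+3)r\}\,\Pi^v(d\zeta),\tag{3.14}$$
and likewise with tildes.

Two balls of radius $Lr$ whose centers are within distance $Lr$ overlap in volume at least $cr^d$. So (3.12) gives
$$I_R(\Pi^v_R,\Pi^{\tilde v}_R)\le C\sum_{(a,b)\text{ relevant}}\int F^*_a\tilde F^*_b\,dz .\tag{3.15}$$
Pointwise,
$$F^*_a\tilde F^*_b\le2F^*_a\tilde F^-_b+2F^-_a\tilde F^*_b+4\alpha_a\tilde\alpha_b .\tag{3.16}$$
Indeed, the first term on the right suffices if $\tilde F^-_b\ge\tilde F_b/2$. The second suffices if $F^-_a\ge F_a/2$. The third suffices in the remaining case.

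**(c) The first two terms of (3.16).** Let $(a,b)$ be relevant. Fix $\zeta=(t,y,\omega)$ with $t\in T_a$ and $w_R(\omega)\le2M$. By (3.2), choose $i$ with $\sigma^i_{tt_b}\ge c_0^2(\ell/2)^H$. If $\eta_0$ is small enough in terms of $c_0$ and $H$, then (3.2) gives $\sigma^i_{ts}\asymp r$ for all $s\in T_b$.

Put $z_*=y+m^i_{tt_b}(\omega)$. If $|z-y|\le Lr$, then $|z-z_*|\le(L+4)Mr$ by (3.11). For such $z$, (3.14) gives
$$\begin{aligned}\tilde F^-_b(z)\le\tilde F_b(z_*)&\le r^{-d}\int\phi_b(s)\,\mathbf 1\{|y'-z_*|\le(L+3)r\}\,\Pi^{\tilde v}(d\zeta')\\&\le C\int\phi_b(s)\,\Gamma(\zeta,\zeta')\,\Pi^{\tilde v}(d\zeta').\end{aligned}$$
The last inequality holds because, by (3.13), $|y'-y-m^i_{ts}(\omega)|\le(L+5)r$ wherever the preceding integrand is nonzero. In particular, $C$ does not depend on $M$.

Integrate over $|z-y|\le Lr$, and then against $r^{-d}\phi_a(t)\Pi^v_R(d\zeta)$. This gives
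$$\int F^*_a\tilde F^-_b\,dz\le C\iint\phi_a(t)\phi_b(s)\,\Gamma(\zeta,\zeta')\,\Pi^v(d\zeta)\,\Pi^{\tilde v}(d\zeta').$$
The same argument bounds $\int F^-_a\tilde F^*_b\,dz$, with $\Gamma(\zeta',\zeta)$ in place of $\Gamma(\zeta,\zeta')$. By (3.12), these two terms contribute at most $CS_R(\Pi^v,\Pi^{\tilde v})$ to (3.15).

**(d) The third term of (3.16).** Let $\nu_a$ be the spatial marginal of $\phi_a\mu^v$. Then $F_a$ is a translate of $r^{-d}\kappa(\cdot/r)*\nu_a$.

Apply the Sobolev inequality on unit balls to $h\mapsto F_a(z+rh)-F_a(z)$. This gives
$$\alpha_a(z)^2\le C\sum_{|\gamma|\le d}\int_{|h|\le(L+5)M}\big|\partial^\gamma_h\big(F_a(z+rh)-F_a(z)\big)\big|^2dh .$$
Integrate in $z$. Plancherel's theorem, the bound $|e^{irh\cdot\xi}-1|\le r|h||\xi|$, and the rapid decay of $\hat\kappa$ give
$$\|\alpha_a\|_2^2\le CM^{d+2}\int|\hat\nu_a(\xi)|^2\psi(r|\xi|)\,d\xi\le CM^{d+2}\,2^{2kH}\,\Delta_{2^{-k}\ell,a}(\mu^v).$$
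The second inequality holds because $\psi(u)/u^2$ is decreasing.

There are at most $C2^{kN}$ indices $a$, and $2^k\le CM^{2/H}$. By Cauchy–Schwarz and the definition of $\Delta_R$,
$$\sum_a\|\alpha_a\|_2\le C\big(M^{d+2}\,2^{k(N+2H+1)}\Delta_R(\mu^v)\big)^{1/2}\le C\big(M^{p_0}\Delta_R(\mu^v)\big)^{1/2},$$
with $p_0=d+2+2(N+2H+1)/H$. The same bound holds with tildes. Since $\sum_{a,b}\int\alpha_a\tilde\alpha_b\le\sum_a\|\alpha_a\|_2\sum_b\|\tilde\alpha_b\|_2$, this proves (3.10).

### Step 5. Closing the estimate

Let $M_R=1+w_R(V)+w_R(\tilde V)$, and let $M_0\ge1$. In (3.8), use (3.9) on $\{M_R\le M_0\}$ and (3.10) on its complement.

By bilinearity and independence, $\mathbb E\,S_R(\Pi^V,\Pi^{\tilde V})=S_R(\Pi,\Pi)$. By Cauchy–Schwarz, the independence of $V$ and $\tilde V$, and (3.6),
$$\begin{aligned}\mathbb E\Big[\mathbf 1_{\{M_R>M_0\}}M_R^{p_0}\sqrt{\Delta_R(\mu^V)\Delta_R(\mu^{\tilde V})}\Big]&\le\big(\mathbb E\,\mathbf 1_{\{M_R>M_0\}}M_R^{2p_0}\big)^{1/2}\,\mathbb E\,\Delta_R(\mu^V)\\&\le\frac C{M_0}\,\mathbb E\,\Delta_R(\mu^V).\end{aligned}$$
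Sum over $R$, and use (3.4), (3.5) and (3.7). Taking the supremum over normalized families $(G_t)$ gives
$$\Lambda\le C+Ce^{CM_0^2}\sqrt\Lambda+\frac C{M_0}\Lambda ,$$
where $C\geq 1$ does not depend on $M_0$ or $T$. Choose $M_0=2C$. Since $\Lambda<\infty$, it follows that $\Lambda$ is bounded by a constant depending only on $d,N,H,n,c_0$. ∎

## 4. Proof of Theorem 1

### Part (i)

*Lower bound.* Let $\mu$ be a probability measure on $K$ of finite energy. By (1.2), its image under $(t,y)\mapsto y-X_t$ almost surely has a density $\vartheta\in L^2$, and $\mathbb E\|\vartheta\|_2^2=\mathcal E(\mu)$. This image is carried by $W(K)$, so $1\le|W(K)|\,\|\vartheta\|_2^2$. Hence $|W(K)|>0$ almost surely, and Jensen's inequality gives $\mathbb E|W(K)|\ge1/\mathcal E(\mu)$.

*Upper bound for compact $K$.* Let $\mathbb Q$ now be the product of Lebesgue measure and the law of $X$ on $C(T,\mathbb R^d)$. Let $K_\eta$ be the closed $\eta$-neighborhood of $K$ in $T\times\mathbb R^d$.

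Take a finite set $T'\subset T$ and order it arbitrarily. Let $G_t(x,\omega)$ be the indicator that $t$ is the first point of $T'$ with $(t,x+\omega_t)\in K_\eta$. Then $G$ is the indicator of
$$E(T')=\{(x,\omega):\ (t,x+\omega_t)\in K_\eta\text{ for some }t\in T'\}.$$
The measure $\mu$ of Proposition 3.1 is carried by $K_\eta$. It has mass $u=\mathbb Q(E(T'))<\infty$ and energy at most $Cu$. If $u>0$, then $\mu/u$ has energy at most $C/u$. So in all cases $u\le C\operatorname{Cap}(K_\eta)$.

Let $T'$ increase to a dense subset of $T$. By continuity of the paths, the union of the sets $E(T')$ contains $\{(x,\omega):x\in W(K)\}$. Therefore $\mathbb E|W(K)|\le C\operatorname{Cap}(K_\eta)$.

The functional $\mathcal E$ is an increasing limit of weakly continuous functionals, so it is lower semicontinuous. Taking a weak limit of almost minimizing measures on $K_\eta$ shows that $\operatorname{Cap}(K_\eta)\downarrow\operatorname{Cap}(K)$ as $\eta\downarrow0$. This proves the bound.

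*Upper bound for Borel $K$.* The set $\{(x,\omega):x\in W(K)\}$ is analytic. The Jankov–von Neumann theorem gives a universally measurable choice, on this set, of a point $(t,x+\omega_t)\in K$. The image of $\mathbb Q$ under this choice has total mass $\mathbb E|W(K)|$. It is finite on bounded sets because $\mathbb E\sup_T|X|^d<\infty$, so it is inner regular. It gives each compact $K'\subset K$ mass at most $\mathbb E|W(K')|\le C\operatorname{Cap}(K)$. This completes (i).

### Part (ii)

Put $v_0=\min_T\operatorname{Var}X^1_t>0$. Constants may now depend on $X$, $T$ and $b$.

*Upper bound.* We divide by a regression coefficient, as in [DMX]. Cover $T$ by finitely many compact sets of $\rho$-diameter at most $\sqrt{v_0}/2$. It suffices to treat one of them, which we again call $T$. Fix $o\in T$, and put
$$\beta(t)=\frac{\operatorname{Cov}(X^1_t,X^1_o)}{\operatorname{Var}X^1_o},\qquad Z_t=\frac{X_t}{\beta(t)} .$$
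Then $|\beta(s)-\beta(t)|\le\rho(s,t)/\sqrt{v_0}$, so $1/2\le\beta\le3/2$. The field $Z-Z_o$ is uncorrelated with $Z_o=X_o$, hence independent of it.

The canonical metric of $Z$ satisfies $\rho_Z\le C\rho$. Conditional variances for $Z$ are at least $4/9$ of those for $X$. In particular, (A2) gives $\rho_Z(s,t)^2\ge\operatorname{Var}(Z^1_s\mid Z^1_t)\ge c\rho(s,t)^2$. So $Z$ satisfies (2.1) and (A2), with a new constant.

Let $\tilde K$ be the image of $K$ under $(t,y)\mapsto(t,y/\beta(t))$. The graph of $X$ hits $K$ exactly when
$$Z_o\in\{y-(Z_t-Z_o):(t,y)\in\tilde K\}.$$
The set on the right is independent of $Z_o$, and $Z_o$ has a bounded density. By part (i) for $Z$, the hitting probability is at most $C\operatorname{Cap}_Z(\tilde K)$.

For $y,y'\in[-b,b]^d$,
$$|y/\beta(t)-y'/\beta(s)|\le2|y-y'|+C|s-t|^H.$$
Hence $p_a(y-y')\le Cp_{3a}\big(y/\beta(t)-y'/\beta(s)\big)$ whenever $a\ge|s-t|^H$. So $\mathcal E_1(\mu)\le C\mathcal E_3(\tilde\mu)$ for every measure $\mu$ on $K$ with image $\tilde\mu$ on $\tilde K$. Lemma 2.1 now gives $\operatorname{Cap}_Z(\tilde K)\le C\operatorname{Cap}(K)$.

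*Lower bound.* Restricting a measure decreases its energy, so we may assume that $K$ is compact. Let $\mu$ be a probability measure on $K$ of finite energy, and put $J_\varepsilon=\int p_\varepsilon(y-X_t)\,d\mu$. Then $\mathbb EJ_\varepsilon\ge c$ for $\varepsilon\le1$.

By (A2), for $s\neq t$,
$$\operatorname{Var}(X^1_t\mid X^1_s-X^1_t)=\frac{\operatorname{Var}(X^1_t)\operatorname{Var}(X^1_s\mid X^1_t)}{\rho(s,t)^2}\ge c .$$
For $s=t$, the left side is at least $v_0$.

Now $\mathbb E[p_\varepsilon(y-X_t)p_\varepsilon(y'-X_s)]$ is the joint density at $(y,y')$ of $X_t$ and $X_s$ perturbed by independent $\mathcal N(0,\varepsilon^2I_d)$ variables. Condition on the difference of the perturbed variables. The variance bound shows that this density is at most $Cp_{\sqrt{\rho(s,t)^2+2\varepsilon^2}}(y-y')$. Hence $\mathbb EJ_\varepsilon^2\le C\mathcal E(\mu)$.

Off the hitting event, $J_\varepsilon\to0$ pointwise, and therefore also in $L^1$. Cauchy–Schwarz then gives $c^2\le C\,\mathcal E(\mu)\,\mathbb P\{\exists t:(t,X_t)\in K\}$. ∎

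## 5. Proofs of Theorems 2–4

### Proof of Theorem 2

*The hypotheses.* In all three cases it is standard that $\rho(s,t)\asymp\sum_j|s_j-t_j|^{H_j}$ on $T$. Here $H_j=H$ for fBm, and $(H_1,H_2)=(1/4,1/2)$ for the heat equation. So (A1) holds with $H=\max_jH_j$ and $\delta(s,t)=\sum_j|s_j-t_j|^{H_j/H}$. In each case $Q=\sum_j1/H_j$.

Take the functions $\pm t_j$ as the $\pi_i$. For (A2), it suffices to show that for each $j$ and all small $h>0$,
$$\operatorname{Var}(X^1_s\mid X^1_u:\ u\in T,\ |u_j-s_j|\ge h)\ge ch^{2H_j}.\tag{5.1}$$
Monotonicity then extends (5.1) to all $h\le\operatorname{diam}T$, with a smaller $c$.

For fBm, (5.1) follows from Pitt's estimate [Pi, Lemma 7.1]:
$$\operatorname{Var}(B^1_s\mid B^1_u:\ |u-s|\ge h)\ge ch^{2H}\qquad(0<h\le|s|).\tag{5.2}$$

For the sheet, it follows from the sectorial nondeterminism of Wu and Xiao [WX]. This bounds the variance of $X^1_s$ given $X^1_{u^1},\dots,X^1_{u^m}$ from below by $c\sum_j\min_{0\le k\le m}|s_j-u^k_j|^{2H_j}$, where $u^0=0$.

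For the heat equation, let $\chi$ be a rescaled smooth bump with $\chi(s)=1$, supported in a box of sides $r^4\times r^2$ centered at $s$. Let $Y$ be the integral of $(\partial_t-\partial_x^2)\chi$ against the first white noise. Duhamel's formula gives $\operatorname{Cov}(Y,X^1_u)=\chi(u)$, and $\operatorname{Var}Y\le Cr^{-8}r^6$. By Cauchy–Schwarz, the variance of $X^1_s$ given the field outside the box is at least $1/\operatorname{Var}Y\geq cr^2$. This implies (5.1).

*The capacity.* By Theorem 1(ii), it remains to show that $\operatorname{Cap}(T\times F)\asymp\mathcal C_{d-Q}(F)$. For a probability measure $\nu$ on $F$ put
$$\mathcal I(\nu)=\int|\hat\nu(\xi)|^2(1+|\xi|)^{-Q}d\xi.$$
By the standard estimates for the Bessel kernel, $\mathcal I(\nu)$ is comparable to the energy defining $\mathcal C_{d-Q}$, uniformly for measures on $[-b,b]^d$.

Normalized Lebesgue measure $\lambda$ on $T$ gives mass $\asymp r^Q$ to $\rho$-balls of radius $r\le1$. Therefore
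$$\mathcal E(\lambda\otimes\nu)=(2\pi)^{-d}\int|\hat\nu(\xi)|^2\iint e^{-|\xi|^2\rho(s,t)^2/2}\lambda(ds)\lambda(dt)\,d\xi\le C\,\mathcal I(\nu).$$

Conversely, let $\mu$ be a probability measure on $T\times F$ with spatial marginal $\nu$. We use the embedding (2.1), with its values of $N$ and $H$. Fix $\xi\ne0$ and put $\ell=|\xi|^{-1/H}$.

The set $T$ is covered by $C(1+|\xi|)^Q$ balls of radius $\ell$. So there is a smooth function $\theta$ equal to $1$ on $T$, with $|\partial^\gamma\theta|\le C_\gamma\ell^{-|\gamma|}$ and with support of volume at most $C\ell^N(1+|\xi|)^Q$. It satisfies
$$\int|\hat\theta(\tau)|^2(1+\ell|\tau|)^{N+2H}d\tau\le C\ell^N(1+|\xi|)^Q .$$
Since $\hat\nu(\xi)=(2\pi)^{-N}\int\hat\theta(-\tau)\hat\mu(\tau,\xi)\,d\tau$, Cauchy–Schwarz gives
$$\frac{|\hat\nu(\xi)|^2}{(1+|\xi|)^Q}\le C\int\frac{\ell^N|\hat\mu(\tau,\xi)|^2}{(1+\ell|\tau|)^{N+2H}}\,d\tau=C\int\frac{|\xi|^2|\hat\mu(\tau,\xi)|^2}{(|\xi|^{1/H}+|\tau|)^{N+2H}}\,d\tau .$$
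Integrating in $\xi$ and using Lemma 2.1, we get $\mathcal I(\nu)\le C\mathcal E(\mu)$. ∎

### Proof of Theorem 3

The measure of the image depends only on the increments of $B$. These are stationary, so we may translate $A$ into a box avoiding $0$. For $K=\mathrm{Gr}_Af$ we have $W(K)=(f-B)(A)$, and $-B$ has the same law as $B$. Now apply Theorem 1(i) and Lemma 2.1. For $f=0$, monotone convergence in (1.2) gives
$$\mathcal E(\nu\otimes\delta_0)=(2\pi)^{-d/2}\iint|s-t|^{-Hd}\nu(ds)\nu(dt).\qquad∎$$

### Proof of Theorem 4

Cover $\mathbb R^N\setminus\{0\}$ by countably many closed cubes $T$ with $\operatorname{diam}T\le\delta_0\wedge\operatorname{dist}(0,T)$. On each cube, the hypotheses give $\rho(s,t)\asymp\sigma(|s-t|)$. They also give (A2) with the functions $\pm t_j$, because $\sigma(r/\sqrt N)\asymp\sigma(r)$.

For (A1), take $H<1$ larger than the index of $\sigma$, and set
$$\varphi(r)=\inf_{0<\theta\le1}\theta^{-1}\sigma(\theta r)^{1/H}.$$
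Potter's bounds for regularly varying functions give $\varphi\asymp\sigma^{1/H}$. The function $\varphi$ is nondecreasing and $\varphi(r)/r$ is nonincreasing, so $\varphi$ is subadditive. Thus $\varphi(|s-t|)$ is a metric. It is doubling because $\sigma$ has positive index.

By Theorem 1(ii) with $K=T\times\{z\}$, the point $z$ is hit on $T$ with positive probability if and only if some probability measure $\nu$ on $T$ satisfies
$$\iint\sigma(|s-t|)^{-d}\,\nu(ds)\,\nu(dt)<\infty.$$
Cauchy–Schwarz over a grid gives $(\nu\otimes\nu)\{|s-t|\le r\}\ge cr^N$ for every such $\nu$ and every $r\le\operatorname{diam}T$. Since $\sigma$ is monotone, the energy of any $\nu$ is at least a constant times that of normalized Lebesgue measure on $T$. The latter is finite exactly when $\int_0^{\delta_0}r^{N-1}\sigma(r)^{-d}dr<\infty$. ∎

## 6. Proof of Theorem 5

This section does not use Theorem 1. We follow the occupation density method of [Pi, Kah]. We estimate moments in physical space rather than in Fourier space, which retains the effect of the drift.

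Choose $\gamma\in(0,1)$ with $H(d+3\gamma)<\dim_{\Psi,H}(\mathrm{Gr}_Af)$. The parabolic Frostman theorem ([TW]; see [EH1, Theorem 2.4]) gives a probability measure $\mu$ on $\mathrm{Gr}_Af$ with
$$\mu(I\times J)\le C|I|^{H(d+3\gamma)}$$
for all intervals $I$ and cubes $J$ of side $|I|^H$. After restricting and normalizing, we may assume that $\mu$ is carried by a compact set $K\subset\mathrm{Gr}_Af$. Since $K$ lies in a graph, the time marginal of $\mu$ has no atoms.

For each fixed $b>0$,
$$\sup_{s\in[0,1],\,z\in\mathbb R^d}\int|t-s|^{-2\gamma H}\,p_{b|t-s|^H}(y-z)\,\mu(dt,dy)<\infty .\tag{6.1}$$
Indeed, consider the part of the integral where $|t-s|\asymp2^{-j}$, and put $r=2^{-jH}$. Summing over spatial cubes of side $r$ bounds this part by $Cr^{-2\gamma-d}r^{d+3\gamma}=Cr^\gamma$. These bounds are summable in $j\ge0$.

Fix an even integer $n$ and times $0=t_0<t_1<\dots<t_n\le1$. Put $a_i=(t_i-t_{i-1})^H$ and $a_{n+1}=1$. The covariance matrix of the variables $(B^1_{t_i}-B^1_{t_{i-1}})/a_i$ has unit diagonal. By (5.2), its determinant is at least $c^n$. So its eigenvalues lie in $[c_n,n]$ for some $c_n>0$.

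Let $q$ be the density of $(B_{t_1},\dots,B_{t_n})$. With $b=\sqrt{2n}$ and $z_0=0$, put $\bar q(z)=\prod_{i=1}^np_{ba_i}(z_i-z_{i-1})$. Write $q$ in terms of the normalized increments and differentiate. A derivative in $z_i$ costs a factor of order $a_i^{-1}+a_{i+1}^{-1}\le2/(a_ia_{i+1})$. So for every $S\subset\{1,\dots,n\}$ and $h\in\mathbb R^d$,
$$\Big|\prod_{i\in S}(h\cdot\nabla_{z_i})\,q(z)\Big|\le C_n\,\bar q(z)\prod_{i\in S}\frac{|h|}{a_ia_{i+1}} .$$

Let $\nabla^h_i$ be the difference operator with step $h$ in the variable $z_i$. Use the fundamental theorem of calculus for those $i$ with $|h|\le a_ia_{i+1}$, and the triangle inequality for the others. Since $\min(1,u)\le u^\gamma$,
$$|\nabla^h_1\cdots\nabla^h_nq(z)|\le C_n|h|^{n\gamma}\prod_{i=1}^na_i^{-2\gamma}\int\bar q\big((z_i+\theta_ih)_i\big)\,\varpi(d\theta),\tag{6.2}$$
where $\varpi=(\mathrm{Leb}_{[0,1]}+\delta_0+\delta_1)^{\otimes n}$ does not depend on the times.

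Put $\vartheta_\varepsilon(x)=\int p_\varepsilon(x-y-B_t)\,\mu(dt,dy)$. With independent standard Gaussian vectors $Y_i$,
$$\mathbb E\big(\vartheta_\varepsilon(x+h)-\vartheta_\varepsilon(x)\big)^n=n!\int_{t_1<\dots<t_n}\mathbb E\big[(\nabla^h_1\cdots\nabla^h_nq)\big((x-y_i-\varepsilon Y_i)_i\big)\big]\,d\mu^{\otimes n}.$$
Insert (6.2) and fix $\theta$ and $(Y_i)$. Integrate successively in $(t_n,y_n),\dots,(t_1,y_1)$ using (6.1). The result is at most $C_n|h|^{n\gamma}$, uniformly in $x$ and $\varepsilon$. The same computation without differences gives $\mathbb E\,\vartheta_\varepsilon(x)^n\le C_n$.

Take $n>2d/\gamma$. By Kolmogorov's criterion, on each ball the $C^{\gamma/2}$ norms of the $\vartheta_\varepsilon$ have bounded expectation. By Fatou's lemma and the Arzelà–Ascoli theorem, almost surely some subsequence of $(\vartheta_{1/m})_{m\geq1}$ converges uniformly on that ball.

Hence, almost surely, the image of $\mu$ under $(t,y)\mapsto y+B_t$ has a continuous density on $\mathbb R^d$. This density has integral $1$, and it vanishes outside the compact set $\{y+B_t:(t,y)\in K\}\subset(B+f)(A)$. The set where it is positive is therefore a nonempty open subset of $(B+f)(A)$. ∎
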